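\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Ex}{\mathcal E}
\newcommand{\er}{\mathbb R}
\newcommand{\en}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm d}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Cur}{Cur}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\lin}{span}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}

\begin{document}
\title[Hausdorff dimension and complementability]{Hausdorff dimension, currents and complementability of Lipschitz-free spaces}
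\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lipschitz-free space over a proper metric space of finite Hausdorff dimension is shown to be complemented in its bidual. In dimension less than $n+1$ the optimal bound is the maximal projection constant of $n$-dimensional normed spaces. This follows from an exact criterion, in terms of metric currents, valid for all proper metric spaces. We also find the best constant for every convex subset of every Banach space, and obtain a projection of norm one for every weakly closed subset of a Hilbert space. In contrast, $\ell^2$ has a uniformly discrete subset whose free space is not complemented in its bidual.
\end{abstract}

\maketitle

\section{Introduction}

To a metric space $M$ one associates the Lipschitz-free space $\F(M)$, a Banach space which turns Lipschitz mappings on $M$ into linear operators, see \cite{GK}. Given $C\ge1$, we say that $\F(M)$ is \emph{$C$-complemented} if there is a linear projection of $\F(M)^{**}$ onto $\F(M)$ of norm at most $C$. Interest in such projections comes from the Lipschitz classification of Banach spaces \cite[Problem 16]{GLZ}. C\'uth, Kalenda and Kaplick\'y \cite[Theorem 1.1]{CKK} proved that $\F(E)$ is $d_{BM}(E,\ell^2_d)$-complemented whenever $E$ is a normed space of finite dimension $d$.

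To describe the later progress, let $\lambda(F,X)$ be the infimum of the norms of projections of a Banach space $X$ onto its subspace $F$, and put
$$\Lambda(X)=\sup\{\lambda(F,X);\ F\subset X,\ \dim F<\infty\}.$$
By the Lindenstrauss--Tzafriri theorem (\cite{LT}, \cite[Section 13.4]{AlKa}), $\Lambda(X)$ is finite exactly when $X$ is isomorphic to a Hilbert space. Braga, Gartland, Lancien, Motakis, Perneck\'a and Schlumprecht \cite{BGLMPS} improved the bound of \cite{CKK} to $\Lambda(E)$. C\'uth and Kalenda \cite{CK} showed that $\Lambda(X)$ is a lower bound for subsets of $X$ with nonempty interior, and that open convex subsets of separable Hilbert spaces have $1$-complemented free spaces. So the optimal constant is known for finite-dimensional normed spaces, and the qualitative problem is solved for separable Banach spaces.

Much less is known without a linear structure. Recall that a metric space is \emph{proper} if its closed balls are compact. For proper $M$, a projection of norm one is known to exist if $M$ is purely $1$-unrectifiable \cite{AGPP,APS}, or geodesic with locally finite Hausdorff measure $\Ha^1$ \cite{BGLMPS}. In both cases there is even an $L$-projection.

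Our main result shows that in the theorem of \cite{CKK} finite dimension may be understood in a purely metric sense. Let $\lambda_n$ be the supremum of $\lambda(F,X)$ over all pairs $F\subset X$ with $\dim F\le n$. Then $\lambda_1=1$, $\lambda_2=\frac43$ by \cite{CL}, and $\lambda_n\le\sqrt n$ by \cite{KS}.

\begin{thm}\label{T:main}
Let $n\ge1$ be an integer and let $M$ be a proper metric space with $\Ha^{n+1}(M)=0$. Then $\F(M)$ is $\lambda_n$-complemented.

The constant is optimal for each $n$: there is a compact metric space $M$ of Hausdorff dimension $n$ such that every projection of $\F(M)^{**}$ onto $\F(M)$ has norm at least $\lambda_n$.
\end{thm}

The completion of a doubling metric space is proper and has finite Hausdorff dimension. Hence we get the following statement. Its first part covers spaces with no bi-Lipschitz embedding into a Hilbert space, such as the Heisenberg group.

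\begin{cor}\
\begin{itemize}
\item The free space over any doubling metric space is complemented in its bidual.
\item The free space over any proper metric space of Hausdorff dimension less than $2$ is $1$-complemented.
\end{itemize}
\end{cor}

Behind Theorem~\ref{T:main} there is a criterion which needs no assumption on dimension. It compares the space $\Der(M)$ of measure-valued derivations on Lipschitz functions with its subspace $\Cur(M)$ of one-dimensional metric currents. Both are defined in Section~\ref{s:der}.

\begin{thm}\label{T:crit}
Let $M$ be a metric space and $C\ge1$.
\begin{itemize}
\item[(a)] If $M$ is proper, then $\F(M)$ is $C$-complemented if and only if there is a projection of $\Der(M)$ onto $\Cur(M)$ of norm at most $C$.
\item[(b)] If $\F(M)$ is $C$-complemented and $N\subset M$ is a proper metric space (for example, a compact set), then $\F(N)$ is $C$-complemented.
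\end{itemize}
\end{thm}

The same method settles the problem for convex sets.

\begin{thm}\label{T:convex}
Let $X$ be a nonzero Banach space and $\emptyset\ne M\subset X$.
\begin{itemize}
\item[(a)] If $\Lambda(X)<\infty$ and $M$ is weakly closed, then $\F(M)$ is $\Lambda(X)$-complemented.
\item[(b)] If $M$ is convex and its affine hull is dense in $X$, then $\F(M)$ is $C$-complemented if and only if $C\ge\Lambda(X)$.
\end{itemize}
\end{thm}

Compared with \cite{BGLMPS,CK}, this gives the sharp upper bound in infinite dimension, and it covers nonconvex sets, convex sets with empty interior, and nonseparable spaces. In particular $\F(H)$ is $1$-complemented for every Hilbert space $H$; the nonseparable case was left aside in \cite{CK}.

One would like to remove properness from Theorems~\ref{T:main} and~\ref{T:crit}(b), and weak closedness from Theorem~\ref{T:convex}(a). A single example shows that none of this can be done.

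\begin{thm}\label{T:example}
There is a countable uniformly discrete set $M\subset\ell^2$ such that $\F(M)$ is not complemented in its bidual and fails the bounded approximation property.
\end{thm}

The first uniformly discrete metric space whose free space fails the bounded approximation property is due to OpenAI \cite{OAI}. We need an example inside $\ell^2$ and give a self-contained construction. We do not know the answer to the following question.

\begin{ques}
Is $\F(M)$ complemented in its bidual for every metric space $M$ of finite Nagata dimension?
\end{ques}

The upper estimates follow the plan of \cite{CKK}: represent a functional by a vector measure, project the measure onto its tangential part, and take the divergence. Here vector measures are replaced by derivations, which are studied in Section~\ref{s:der}. In Section~\ref{s:bidual} we pass from projections onto currents to projections onto $\F(M)$ and back. Projections onto currents are built in Section~\ref{s:tangent}. The point is that only the range has to have finite-dimensional fibres; the space of all derivations may be huge. Section~\ref{s:lower} contains the lower estimate and Section~\ref{s:graphs} the construction for Theorem~\ref{T:example}. The theorems are deduced in Section~\ref{s:final}.

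\section{Preliminaries}

All vector spaces are real. Since completion does not change the free space, $(M,d)$ will be a complete metric space with a base point $0$ and at least two points. Closed balls are denoted by $B(x,r)$. We write $\Lip(M)$ for the space of Lipschitz functions, $L(f)$ for the Lipschitz constant, and $f^{(r)}=\max(-r,\min(r,f))$ for the truncation of $f$ at level $r$.

We identify $\F(M)^*$ with $\Lip(M)$ modulo constants. So $\F(M)^{**}$ consists of the linear functionals on $\Lip(M)$ bounded by a multiple of $L$, and $\F(M)$ is the closed span of the functionals $\delta(x):f\mapsto f(x)-f(0)$. A set or a net of functions is \emph{$L$-bounded} if its Lipschitz constants are bounded. By the Banach--Dieudonn\'e theorem, an element of $\F(M)^{**}$ lies in $\F(M)$ if and only if it is continuous for pointwise convergence on $L$-bounded sets.

Let $\widetilde M=\{(x,y)\in M^2;\ x\neq y\}$. For $f\in\Lip(M)$ let $Df$ be the continuous extension of $(f(x)-f(y))/d(x,y)$ to the \v Cech--Stone compactification $\beta\widetilde M$. As $\norm{Df}_\infty=L(f)$, every $\Psi\in\F(M)^{**}$ has a \emph{de Leeuw representation}, that is, a Radon measure $\mu$ on $\beta\widetilde M$ with
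$$\norm\mu=\norm\Psi,\qquad \Psi(f)=\int Df\di\mu\quad\text{for }f\in\Lip(M).$$

By $\M(M)$ we denote the order complete Banach lattice of finite signed Radon measures on $M$. If $\nu\ge0$, the set $\{\sigma;\ \abs\sigma\le\nu\}$ is weakly compact, and weak convergence in it is tested by bounded Borel functions. We say that $\sigma$ vanishes on a Borel set $B$ if $\abs\sigma(B)=0$.

Two standard facts on projection constants will be used. First, $\lambda_n=\lambda(F,\ell^\infty)$ for some $n$-dimensional $F\subset\ell^\infty$. This follows from the injectivity of $\ell^\infty$ and the compactness of the Banach--Mazur compactum. Second, let $\dim F<\infty$ and let $(E_\alpha)$ be an upward directed family of finite-dimensional subspaces containing $F$, with dense union in $X$. Taking a pointwise limit of projections along an ultrafilter we get
\begin{equation}\label{eq:local}
\lambda(F,X)=\sup_\alpha\lambda(F,E_\alpha).
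\end{equation}

\section{Derivations and currents}\label{s:der}

Let $\tau$ be either the metric topology of $M$ or, if $M$ is a closed subset of a Banach space, the weak topology. Let $A$ be the algebra of bounded $\tau$-continuous Lipschitz functions on $M$. Words such as Borel and compact refer to the metric unless $\tau$ is mentioned.

On any finite set $S$, a $1$-Lipschitz function $f$ agrees with a $1$-Lipschitz element of $A$. For the metric topology it suffices to truncate. For the weak topology we truncate the function
\begin{equation}\label{eq:maxmin}
\max_{x\in S}\min_{y\in S}g_{x,y},
\end{equation}
where $g_{x,y}$ is a $1$-Lipschitz affine function on the Banach space which agrees with $f$ at $x$ and $y$. Hence every $f\in\Lip(M)$ is the pointwise limit of a net $(f_\alpha)$ in $A$ with $L(f_\alpha)\le L(f)$ and $\norm{f_\alpha}_\infty\le\norm f_\infty$. Such a net converges uniformly on compact sets. In particular, $A$ separates the points of $\F(M)$ and is dense in $L^1(\nu)$ for each nonnegative $\nu\in\M(M)$.

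A \emph{derivation} is a linear mapping $b:A\to\M(M)$ such that, for some nonnegative $\nu\in\M(M)$,
$$b(fg)=f\,b(g)+g\,b(f),\qquad \abs{b(f)}\le L(f)\,\nu\qquad(f,g\in A).$$
The least such $\nu$ is denoted by $\abs b$. With the norm $\norm b=\abs b(M)$ the derivations form a Banach space $\Der(M,\tau)$. If $g\in L^1(\abs b)$, then $gb$ is a derivation and $\abs{gb}=\abs g\abs b$.

If $h,u\in A$ and $hu=0$, the Leibniz rule shows that $b(h)$ vanishes on $\{u\ne0\}$. Let $f$ be any $\tau$-continuous Lipschitz function. Taking $u=(r-\abs f)^+$ we see that the measures $b(f^{(s)})$, $s\ge r$, agree on $\{\abs f<r\}$. So we may define $b(f)$ as their norm limit. This extension is linear (use $u=(r-\abs f-\abs g)^+$) and still satisfies $\abs{b(f)}\le L(f)\abs b$. We put
$$\partial b(f)=b(f)(M).$$

A derivation $c$ is a \emph{current} if $c(f_i)\to0$ weakly for every $L$-bounded sequence $(f_i)$ in $A$ tending uniformly to $0$. The currents form a closed subspace $\Cur(M,\tau)$, and $gc$ is a current whenever $c$ is a current and $g\in L^1(\abs c)$. We omit $\tau$ if it is the metric topology.

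Up to notation, currents are the derivations of Weaver \cite{We} and the metric $1$-currents of Ambrosio and Kirchheim \cite{AK}; see \cite{Sch} for a comparison and \cite{BDP} for boundaries as elements of $\F(M)$. Part (a) of the next lemma is standard in those theories. Part (b) is a metric version of \cite[Proposition 6.6]{CKK}.

\begin{lemma}\label{L:current}\
\begin{itemize}
\item[(a)] Each current $c$ has a unique linear extension to $\Lip(M)$ which is pointwise-to-weak continuous on $L$-bounded sets. For $f\in\Lip(M)$ we have $\abs{c(f)}\le L(f)\abs c$, and $c(f)$ vanishes on $\{f=0\}$. In particular, $\partial c\in\F(M)$ and $\norm{\partial c}\le\norm c$.
\item[(b)] If $b$ is a derivation and $\partial b$ agrees on $A$ with an element of $\F(M)$, then $b$ is a current.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $f\in A$ and $\eps>0$ we have $f-f^{(\eps)}=(f-f^{(\eps)})\cdot\min(1,\abs f/\eps)$. Both factors are zero on $\{f=0\}$, so $c(f-f^{(\eps)})$ vanishes there. Letting $\eps\to0$ we get the same for $c(f)$. We refer to this property as \emph{locality}.

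Let $(f_\alpha)$ be an $L$-bounded net in $A$ tending pointwise to $0$ and let $g$ be a bounded Borel function. We claim that $\int g\di c(f_\alpha)\to0$. Since $\abs c$ is Radon, we may suppose that $g=0$ outside a compact set $K$. Then $\eps_\alpha=\max_K\abs{f_\alpha}\to0$. By locality, truncating $f_\alpha$ at level $\eps_\alpha$ does not change the integral. The truncations tend to $0$ uniformly, and the claim follows.

Thus on each set $\{f\in A;\ L(f)\le r\}$ the mapping $c$ is uniformly continuous from the pointwise to the weak uniformity, with values in a weakly compact set. By density it extends as required, with the same bound. The Leibniz rule passes to all bounded Lipschitz functions, because their approximating nets are uniformly bounded and converge in $L^1(\abs c)$. The first paragraph now gives locality for these functions, and truncation gives it in general.

(b) Let $\partial b=m$ on $A$, where $m\in\F(M)$, and let $(f_i)$ be as in the definition of a current. For $g\in A$,
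$$\int g\di b(f_i)=\ip m{gf_i}-\int f_i\di b(g)\to0.$$
This suffices, as $A$ is dense in $L^1(\abs b)$ and $\abs{b(f_i)}\le L(f_i)\abs b$.
\end{proof}

For $\nu\ge0$ let $\Der_\nu$ and $\Cur_\nu$ consist of the derivations, respectively currents, with $\abs b\ll\nu$. It is enough to construct projections on these subspaces.

\begin{lemma}\label{L:glue}
Suppose that for each nonzero $\nu_0\ge0$ there are a nonzero $\nu\ge0$ with $\nu\ll\nu_0$ and a projection of $\Der_\nu$ onto $\Cur_\nu$ of norm at most $C$. Then there is a projection of $\Der(M,\tau)$ onto $\Cur(M,\tau)$ of norm at most $C$.
\end{lemma}

\begin{proof}
Take a maximal family $(\nu_i)$ of mutually singular nonzero measures admitting such projections $\Pi_i$. No nonzero measure is singular to all $\nu_i$. Hence each measure is the sum of its absolutely continuous parts with respect to the $\nu_i$. Let $b_i(f)$ be the $i$-th part of $b(f)$. Then $b_i$ depends linearly on $b$ and has the form $1_{B_i}b$, so it is a current if $b$ is. Moreover, $b=\sum b_i$ and $\norm b=\sum\norm{b_i}$. Put $\Pi b=\sum\Pi_ib_i$.
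\end{proof}

\section{The bidual and projections onto currents}\label{s:bidual}

The upper estimates will be proved in two settings:
\begin{itemize}
\item[(P)] $M$ is proper and $\tau$ is the metric topology;
\item[(H)] $M$ is a weakly closed subset of a Banach space $X$ isomorphic to a Hilbert space, and $\tau$ is the weak topology.
\end{itemize}
In both of them closed balls are $\tau$-compact, and the support of a $\tau$-Radon measure $\sigma\ge0$ on a ball is separable in the metric. To check the latter in case (H), let $(e_i)$ be an orthonormal basis for an equivalent inner product. Then $\sum_i\int\ip x{e_i}^2\di\sigma(x)<\infty$, so all but countably many coordinates vanish on the support.

The next proof discards the part of a de Leeuw representation at infinity and splits the rest into a diagonal and an off-diagonal part. Such splittings are studied in \cite{AP,APS}.

\begin{prop}\label{P:sufficient}
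Assume (P) or (H) and let $C\ge1$. If there is a projection $\Pi$ of $\Der(M,\tau)$ onto $\Cur(M,\tau)$ with $\norm\Pi\le C$, then $\F(M)$ is $C$-complemented.
\end{prop}

\begin{proof}
Let $\Psi\in\F(M)^{**}$ have a de Leeuw representation $\mu$. Let $\xi,\rho:\beta\widetilde M\to[0,\infty]$ be the continuous extensions of $d(x,0)$ and $d(x,y)$, and let $Z=\{\xi+\rho<\infty\}$. Put $\chi_R=(1-d(\cdot,0)/R)^+$. For $f\in A$ the function $D(\chi_Rf)$ differs from $(1-\xi/R)^+Df$ by at most $\norm f_\infty/R$, and $Df=0$ on $\{\rho=\infty\}$. Therefore
$$\Psi^0(f):=\lim_{R\to\infty}\Psi(\chi_Rf)=\int_ZDf\di\mu,\qquad f\in A.$$
The mapping $\Psi\mapsto\Psi^0$ is linear, and $\Psi^0=\Psi|_A$ if $\Psi\in\F(M)$.

The set $Z$ is the union of the closures $Z_R$ of $\widetilde M\cap B(0,R)^2$, $R\in\en$. Since $\widetilde M$ is normal, $Z_R$ is the \v Cech--Stone compactification of this set. So the two coordinates extend to mappings $p,q:Z\to M$ which are $\tau$-continuous on each $Z_R$. By continuity,
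$$\rho\,Df=f\circ p-f\circ q,\qquad D(fg)=(f\circ p)Dg+(g\circ q)Df\qquad\text{on }Z$$
for $f,g\in A$. The first identity gives $d(p,q)\le\rho$. The images of $\abs\mu|_{Z_R}$ under $p$ and $q$ have separable supports, and closed balls are $\tau$-closed. Hence, outside a $\abs\mu$-null set, $p$ and $q$ are Borel mappings with separable range. We may thus define
$$m=\int_{Z\cap\{\rho>0\}}\frac{\delta(p)-\delta(q)}\rho\di\mu,\qquad b(f)=p_*\big(1_{Z\cap\{\rho=0\}}Df\cdot\mu\big),$$
the first as a Bochner integral in $\F(M)$. As $p=q$ where $\rho=0$, $b$ is a derivation. We have
\begin{equation}\label{eq:decomp}
\Psi^0=m+\partial b\ \text{ on }A,\qquad m\in\F(M),\ b\in\Der(M,\tau),
\end{equation}
and $\norm m+\norm b\le\norm\Psi$.

Put $Q\Psi=m+\partial\Pi b\in\F(M)$, where $(m,b)$ is any pair satisfying \eqref{eq:decomp}. The choice of the pair is irrelevant. Indeed, if $m+\partial b=0$ on $A$, then $b$ is a current by Lemma~\ref{L:current}(b). So $m+\partial\Pi b=m+\partial b$ is an element of $\F(M)$ vanishing on $A$, hence zero. It follows that $Q$ is linear and $\norm Q\le C$. For $\Psi\in\F(M)$ the pair $(\Psi,0)$ shows that $Q\Psi=\Psi$.
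\end{proof}

The converse holds in every complete metric space. In the rest of this section $\tau$ is the metric topology. We first isolate the part of a functional which is a derivation at a given point.

\begin{lemma}\label{L:point}
Let $\Psi\in\F(M)^{**}$ and $x\in M$. There is $\Theta\in\F(M)^{**}$ such that $\norm\Theta\le\norm\Psi$, $\Theta(fg)=f(x)\Theta(g)+g(x)\Theta(f)$ for $f,g\in A$, and
$$\omega(r):=\sup\{\abs{\Psi(f)-\Theta(f)};\ L(f)\le1,\ \norm f_\infty\le r,\ f=0\text{ outside }B(x,r)\}$$
tends to $0$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $\mu$ be a de Leeuw representation of $\Psi$ and let $h:\beta\widetilde M\to[0,\infty]$ extend $(y,z)\mapsto\max(d(x,y),d(x,z))$. Then $\Theta(f)=\int_{\{h=0\}}Df\di\mu$ has the first two properties. Let $f$ be as in the definition of $\omega(r)$. If $h(y,z)=d(x,z)>2r$, then $f(z)=0$, and either $f(y)=0$ or $d(y,z)\ge h(y,z)/2$. Thus $\abs{Df}\le\min(1,2r/h)$ and
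$$\omega(r)\le\int_{\{h>0\}}\min(1,2r/h)\di\abs\mu\to0.$$
\end{proof}

\begin{prop}\label{P:necessary}
If $\F(M)$ is $C$-complemented, there is a projection $\Pi$ of $\Der(M)$ onto $\Cur(M)$ such that $\abs{\Pi b}\le C\abs b$ for all $b$.
\end{prop}

\begin{proof}
Let $Q:\F(M)^{**}\to\F(M)$ be a projection with $\norm Q\le C$. For $b\in\Der(M)$, $f\in\Lip(M)$ and a Borel set $B$ put
$$m_b(f)(B)=\ip{Q\partial(1_Bb)}f.$$
This is additive in $B$ and bounded by $CL(f)\abs b(B)$. So $m_b(f)$ is a measure, bilinear in $(b,f)$. For bounded Borel $g$ we have $\int g\di m_b(f)=\ip{Q\partial(gb)}f$. Hence $m_b$ has the continuity property required of currents, and $m_c=c$ if $c$ is a current. We now modify $m_b$ to obtain the Leibniz rule.

{\tt Step 1.} Definition of $\Pi b$.

Suppose $b\ne0$. By the lifting theorem \cite{IT} there is a linear isometric choice of bounded $\abs b$-measurable representatives of the elements of $L^\infty(\abs b)$. Let $\Psi_x(f)$ be the value at $x$ of the chosen density of $m_b(f)$. Then $\Psi_x\in\F(M)^{**}$ and $\norm{\Psi_x}\le C$. Let $\Theta_x$ and $\omega_x$ be given by Lemma~\ref{L:point} for $\Psi_x$ and $x$.

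Fix a separable Borel set carrying $\abs b$. For each $k\in\en$ split it into countably many nonempty Borel sets $B_{kj}$ of diameter at most $1/k$. Put $\chi_{kj}=(1-k\dist(\cdot,B_{kj}))^+$ and
$$\Pi_kb(f)=\sum_j1_{B_{kj}}\big(m_b(\chi_{kj}f)-f\,m_b(\chi_{kj})\big),\qquad f\in A.$$
The density of this measure at $x\in B_{kj}$ is $a_k(f,x)=\Psi_x(\varphi)$, where $\varphi=\chi_{kj}\cdot(f-f(x))$. Let $L(f)\le1$. Then $\varphi=0$ outside $B(x,2/k)$, $\norm\varphi_\infty\le2/k$, $L(\varphi)\le3$ and $\Theta_x(\varphi)=\Theta_x(f)$. Thus
\begin{equation}\label{eq:densities}
\abs{a_k(f,x)}\le3C,\qquad\abs{a_k(f,x)-\Theta_x(f)}\le3\omega_x(2/k).
\end{equation}
So the series converges in norm, $x\mapsto\Theta_x(f)$ is $\abs b$-measurable, and $\Pi_kb(f)$ converges in norm to the measure $\Pi b(f)$ with this density. The properties of $\Theta_x$ show that $\Pi b$ is a derivation with $\abs{\Pi b}\le C\abs b$.

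{\tt Step 2.} $\Pi$ is linear and fixes currents.

The formula for $\Pi_kb$ does not involve the lifting, and $\Theta_x$ does not involve the sets $B_{kj}$. So $\Pi b$ depends on neither. For finitely many derivations we may use the same sets $B_{kj}$, which proves linearity. If $c$ is a current, then $m_c=c$ and the Leibniz rule gives $\Pi_kc=c$.

{\tt Step 3.} $\Pi b$ is a current.

Let $f_i\to0$ uniformly with $L(f_i)\le1$. For fixed $k$, each summand of $\Pi_kb(f_i)$ tends weakly to $0$. By the first inequality in \eqref{eq:densities}, so does the sum. The functions $x\mapsto\sup_i\abs{a_k(f_i,x)-\Theta_x(f_i)}$ are measurable and bounded by $4C$, and by the second inequality they tend to $0$ as $k\to\infty$. Hence $\Pi_kb(f_i)\to\Pi b(f_i)$ in norm, uniformly in $i$. It follows that $\Pi b(f_i)\to0$ weakly.
\end{proof}

\section{Tangent spaces and upper estimates}\label{s:tangent}

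We begin with the metric topology. That Hausdorff dimension bounds the number of independent tangent directions of a measure is a known consequence of the work of De Philippis and Rindler, cf.\ \cite{DMR}. We derive the version we need from the following two results.
\begin{itemize}
\item[(A)] Each element of $\F(\er^k)$ has the form $\varphi\mapsto\int\ip{\nabla\varphi}G\di x$ for some $G\in L^1(\er^k,\er^k)$ \cite[Theorem 1.1]{CKK0}.
\item[(B)] Let $\mu$ be a measure on $\er^k$ with values in $k\times k$ matrices, whose rows have zero distributional divergence. Then the matrix $\mathrm d\mu/\mathrm d\abs\mu$ is noninvertible almost everywhere with respect to the Lebesgue-singular part of $\abs\mu$ (\cite[Theorem 1.1]{DR} for the divergence operator).
\end{itemize}

\begin{lemma}\label{L:rank}
Let $k\ge2$. Suppose that $c_1,\dots,c_k\in\Cur(M)$, $f_1,\dots,f_k\in A$ and a nonzero measure $\nu\ge0$ satisfy
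\begin{equation}\label{eq:dual}
c_i(f_j)=\delta_{ij}\,\nu,\qquad i,j\le k.
\end{equation}
Then $\Ha^k(M)>0$.
\end{lemma}

\begin{proof}
Put $f=(f_1,\dots,f_k)$ and $\sigma=f_*\nu$. The Leibniz rule gives $c_i(\varphi\circ f)=(\partial_i\varphi\circ f)\nu$ for polynomials $\varphi$. By $C^1$ approximation on a cube containing $f(M)$, this holds for all smooth $\varphi$. The functional $\varphi\mapsto\ip{\partial c_i}{\varphi\circ f}$ belongs to $\F(\er^k)$. So by (A) there are $G_i\in L^1(\er^k,\er^k)$ with
$$\int\partial_i\varphi\di\sigma=\int\ip{\nabla\varphi}{G_i}\di x,\qquad\varphi\in C_c^\infty(\er^k).$$
Let $G$ be the matrix with rows $G_i$ and $I$ the identity matrix. By (B) applied to $I\sigma-G\di x$, the singular part of $\sigma$ is zero. Hence the Lipschitz image $f(M)$ is not Lebesgue null.
\end{proof}

We also use the Hahn--Banach--Kantorovich theorem \cite[Theorem 1.25]{AB}. It says that a linear mapping from a subspace into an order complete vector lattice, dominated by a sublinear mapping on the whole space, has a linear extension with the same domination.

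\begin{prop}\label{P:finite}
If $n\ge1$ and $\Ha^{n+1}(M)=0$, there is a projection of $\Der(M)$ onto $\Cur(M)$ of norm at most $\lambda_n$.
\end{prop}

\begin{proof}
We verify the assumption of Lemma~\ref{L:glue}. Fix a nonzero $\nu_0\ge0$.

{\tt Step 1.} Coordinates on currents.

Let $k\ge0$ be the largest integer for which \eqref{eq:dual} can be satisfied with $0\ne\nu\ll\nu_0$ and $c_i\in\Cur_\nu$. By Lemma~\ref{L:rank}, $k\le n$. Fix such data and write $[b]=\mathrm d\abs b/\mathrm d\nu$ for $b\in\Der_\nu$. Restricting to a set of positive measure, we may assume that the functions $[c_i]$ are bounded.

We claim that a current $c\in\Cur_\nu$ with $c(f_j)=0$ for all $j$ is zero. Otherwise $c(f)=\phi\nu\neq0$ for some $f\in A$. Choose $B$ with $\nu(B)>0$ on which $\abs\phi$ is bounded away from zero, and put $c'=1_B\phi^{-1}c$. Write $c_i(f)=\phi_i\nu$. The currents $1_Bc_i-\phi_ic'$ ($i\le k$) and $c'$, the functions $f_1,\dots,f_k,f$ and the measure $1_B\nu$ contradict the maximality of $k$.

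If $k=0$, then $\Cur_\nu=\{0\}$ and we are done. Otherwise, for $a\in L^1(\nu,\er^k)$ put $c_a=\sum a_ic_i$. By the claim, $a\mapsto c_a$ is an isomorphism onto $\Cur_\nu$, with inverse $a(c)=(\mathrm dc(f_j)/\mathrm d\nu)_{j\le k}$. For constant $a\in\mathbb Q^k$ put $N_x(a)=[c_a](x)$. Outside a null set, $N_x$ is subadditive and absolutely homogeneous over $\mathbb Q$, and
$$\max_j\frac{\abs{a_j}}{L(f_j)}\le N_x(a)\le\sum_j\abs{a_j}\norm{[c_j]}_\infty.$$
So $N_x$ extends to a norm on $\er^k$. Approximation by simple functions gives $[c_a](x)=N_x(a(x))$ almost everywhere, for each $a\in L^1(\nu,\er^k)$.

{\tt Step 2.} Extension of the coordinates to derivations.

Let $0<\eps<1$. For every norm $N'$ on $\er^k$ there is a norm $N=\max_{l\le r}\abs{u_l}$, given by finitely many linear forms with rational coefficients, such that $N\le N'\le(1+\eps)N$. So, up to a null set, $M$ splits into countably many Borel sets $B$, on each of which $N\le N_x\le(1+\eps)N$ for a fixed such $N$.

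Fix one of these sets. The mapping $(u_l)_l$ embeds $(\er^k,N)$ isometrically into $\ell^\infty_r$. It therefore has a left inverse $R:\ell^\infty_r\to(\er^k,N)$ with $\norm R\le\lambda_n$. The linear mapping $c\mapsto1_Bu_l(a(c))$ from $\Cur_\nu$ to $L^1(\nu)$ is dominated by the sublinear mapping $b\mapsto1_B[b]$. So it extends to a linear $U_l:\Der_\nu\to L^1(\nu)$ with $\abs{U_lb}\le1_B[b]$. Put
$$a^\eps(b)=R(U_1b,\dots,U_rb)\quad\text{on }B.$$
Doing this for every $B$ we get a linear mapping $a^\eps:\Der_\nu\to L^1(\nu,\er^k)$ with
$$a^\eps(c)=a(c)\ \text{ for }c\in\Cur_\nu,\qquad N_x(a^\eps(b)(x))\le(1+\eps)\lambda_n[b](x)\ \text{ a.e.}$$
For fixed $b$, the functions $a^\eps(b)$ have a common integrable majorant. Hence they have a weak limit $a^0(b)$ along a fixed ultrafilter on $(0,1)$ converging to $0$. Then $b\mapsto c_{a^0(b)}$ is a linear projection onto $\Cur_\nu$. Its norm is at most $\lambda_n$, by weak lower semicontinuity of the norm.
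\end{proof}

In setting (H) the tangent spaces are subspaces of $X$ and we project inside $X$. Measurable fields of projections were used for this purpose in \cite[Section 7]{CKK} and \cite{BGLMPS} when $\dim X<\infty$.

\begin{lemma}\label{L:module}
Let $X$ be reflexive with $\Lambda(X)<\infty$ and let $\nu\ge0$ be a finite measure. Let $V\subset L^1(\nu,X)$ be a closed subspace stable under multiplication by $L^\infty(\nu)$. Then there is a projection onto $V$ of norm at most $\Lambda(X)$.
\end{lemma}

\begin{proof}
Fix a finite set $S\subset V$ and $0<\eps<1$. Given a linearly independent tuple $w=(w_1,\dots,w_k)$ in $X$, choose biorthogonal functionals $w_i^*$ with $\norm{\sum w_i^*\otimes w_i}<\Lambda(X)+\eps$. For $z$ in a small neighbourhood of $w$, the matrix $(w_i^*(z_j))$ has a uniformly bounded inverse $(\alpha_{ji})$, and $P_z=\sum\alpha_{ji}w_i^*\otimes z_j$ is a projection onto $\lin z$ of norm less than $\Lambda(X)+\eps$.

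The elements of $S$ are essentially separably valued. So, up to a null set, there is a countable measurable partition with the following property. On each piece, a fixed subfamily $v_1,\dots,v_k$ of $S$ gives a basis $z(x)=(v_j(x))_j$ of $\lin\{v(x);\ v\in S\}$, and $z(x)$ stays in one of the neighbourhoods above. Put $T_{S,\eps}u(x)=P_{z(x)}u(x)$, which is $0$ if $k=0$. Then $T_{S,\eps}$ is linear, fixes $S$, and
$$\norm{T_{S,\eps}u(x)}\le(\Lambda(X)+\eps)\norm{u(x)}.$$
On each piece $T_{S,\eps}u$ is a combination of the $v_j$ with measurable coefficients. By dominated convergence it belongs to $V$.

Since $X$ is reflexive, subsets of $L^1(\nu,X)$ with an integrable majorant are relatively weakly compact \cite[Theorem IV.2.1]{DU}. The required projection is the pointwise weak limit of $T_{S,\eps}$ along an ultrafilter for which $S$ increases to $V$ and $\eps\to0$.
\end{proof}

\begin{prop}\label{P:hilbert}
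In setting (H) there is a projection of $\Der(M,\tau)$ onto $\Cur(M,\tau)$ of norm at most $\Lambda(X)$.
\end{prop}

\begin{proof}
Fix $\nu\ge0$ and $b\in\Der_\nu$. For each Borel set $B$, the functional $x^*\mapsto b(x^*)(B)$ is an element of $X^{**}=X$ of norm at most $\abs b(B)$. By the Radon--Nikod\'ym property there is a unique $v_b\in L^1(\nu,X)$ with $b(x^*)=\ip{x^*}{v_b}\nu$ for all $x^*\in X^*$. The mapping $b\mapsto v_b$ is linear and $\norm{v_b}_1\le\norm b$.

Let $c\in\Cur_\nu$. If $g$ has the form \eqref{eq:maxmin}, then $M$ is covered by the sets $\{g=g_{x,y}\}$. Locality gives $\abs{c(g)}\le\norm{v_c(\cdot)}\nu$. By Lemma~\ref{L:current}(a) the same follows for every $1$-Lipschitz $g$, so $\norm c=\norm{v_c}_1$. Thus $J:c\mapsto v_c$ is an isometry of $\Cur_\nu$ onto a subspace $V$ as in Lemma~\ref{L:module}. If $T$ is the projection from that lemma, then $b\mapsto J^{-1}Tv_b$ projects $\Der_\nu$ onto $\Cur_\nu$. We conclude by Lemma~\ref{L:glue}.
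\end{proof}

\section{A lower estimate}\label{s:lower}

For sets with nonempty interior the following estimate is due to C\'uth and Kalenda \cite{CK}. We need it also for sets which consist of a ball of $F$ and only countably many other points.

\begin{prop}\label{P:lower}
Let $M$ be a closed subset of a Banach space $X$, and let $\{0\}\ne F\subset E\subset X$ be finite-dimensional subspaces. Suppose that $K=rB_F\subset M$ for some $r>0$, and that for some positive $t_i\to0$
$$\sup\{\dist(y,M);\ y\in K+t_iB_E\}=o(t_i).$$
If $\F(M)$ is $C$-complemented, then $\lambda(F,E)\le C$.
\end{prop}

\begin{proof}
Let $\nu$ be the normalized Lebesgue measure of $F$ on $K$. Let $u$ be a smooth probability density on $E$ supported in $B_E$, and put $u_i=t_i^{-\dim E}u(\cdot/t_i)$. Given a bounded Lipschitz function $f$ on $M$, extend it to $X$ preserving $L(f)$ and $\norm f_\infty$, and let $\tilde f$ be the restriction of the extension to $E$. For $v\in E$ put
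$$b_v(f)=\Big(\lim_i\partial_v(u_i*\tilde f)|_K\Big)\nu.$$
The limit is taken in the weak$^*$ topology of $L^\infty(\nu)$ along a fixed free ultrafilter.

Any two Lipschitz extensions of $f$ differ by $o(t_i)$ on $K+t_iB_E$, and $\norm{\partial_vu_i}_1=O(1/t_i)$. So all of them give the same limit, and $b_v(f)$ is bilinear in $(v,f)$. Clearly $\abs{b_v(f)}\le L(f)\norm v\nu$. On $K$ we have
$$\partial_v(u_i*(\tilde f\tilde g))=u_i*(\tilde f\,\partial_v\tilde g+\tilde g\,\partial_v\tilde f)=f\,\partial_v(u_i*\tilde g)+g\,\partial_v(u_i*\tilde f)+O(t_i).$$
Hence $b_v\in\Der(M)$. Also $b_v(x^*)=x^*(v)\nu$ for $x^*\in X^*$. If $v\in F$ and $\varphi$ is smooth with compact support in the relative interior of $K$, then $\int\varphi\di b_v(f)=-\int f\,\partial_v\varphi\di\nu$. Such $\varphi$ are dense in $L^1(\nu)$, so $b_v$ is a current for $v\in F$.

Let $\Pi$ be given by Proposition~\ref{P:necessary}. Define $P:E\to X^{**}$ by $\ip{Pv}{x^*}=\ip{\partial\Pi b_v}{x^*}$. Then $\norm P\le C$ and $Pv=v$ for $v\in F$. The measure $\abs{\Pi b_v}$ is carried by $K$. By locality $Pv$ annihilates $F^\perp$, that is, $Pv\in F$.
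\end{proof}

\section{Labelled graphs in Hilbert space}\label{s:graphs}

Recall that a Banach space has the \emph{$C$-bounded approximation property} ($C$-BAP) if its identity is a pointwise limit of a net of finite-rank operators of norm at most $C$. This section is devoted to the following statement.

\begin{prop}\label{P:graphs}
For each integer $t\ge2$ there is a countable bounded $1$-separated set $M_t\subset\ell^2$ such that $\F(M_t)$ fails the $C$-BAP whenever $C<t/11$.
\end{prop}

The set will be a union of finite graphs, no two of which carry the same long word. A good finite-rank operator would move one graph into the preceding ones and produce an almost invariant function on a $4$-regular forest. We use labelled graphs and their products as in Stallings \cite{St}, and the covers of Arzhantseva, Guentner and \v Spakula \cite{AGS}. The final count is the one by which graphs of large girth fail property A \cite{Wi}.

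Let $S=\{a,b\}\times\{1,2,3,4\}$ and let $\Gamma$ be the free group on $S$. A \emph{labelled graph} is a directed graph with edges labelled by $S$, such that each label enters and leaves each vertex at most once. It is \emph{full} if each label enters and leaves each vertex exactly once; then $\Gamma$ acts on its vertices from the right. Paths may use edges in both directions and carry words in $S\cup S^{-1}$. A path has no backtracking if and only if its word is reduced. Every labelled graph can be made full by attaching trees.

The product $G\times K$ has pairs of vertices as vertices, and one edge labelled $s$ for each pair of edges labelled $s$. If $K$ is full, then $G\times K$ is a cover of $G$. A cover, with the lifted labels, carries the same words as the graph it covers.

\begin{lemma}\label{L:words}
There are finite connected $4$-regular labelled graphs $G_n$ and integers $L_n$ such that, for $m<n$, no reduced word of length $L_n$ is carried by both $G_m$ and $G_n$.
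\end{lemma}

\begin{proof}
Each $G_n$ will be the Cayley graph of a finite quotient of the free group on $a,b$, with edges coloured by $1,\dots,4$. Suppose that $G_1,\dots,G_{n-1}$ have $N$ vertices in total. By residual finiteness, for any $L$ there is such a Cayley graph of girth greater than $L$. Colour its edges independently and uniformly.

For each path of length $L$ without backtracking, consider the event that its word is carried by an earlier graph. The edges of the path are distinct, and a path in an earlier graph is determined by its initial vertex and its word in $a,b$. So the event has probability at most $N4^{-L}$. Each of the paths shares an edge with at most $2L^23^{L-1}$ of them, itself included. For large $L$ we have $\mathrm e\cdot N4^{-L}\cdot2L^23^{L-1}\le1$. By the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}, this inequality ensures that some colouring avoids all the events. Put $L_n=L$.
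\end{proof}

The next lemma comes from \cite{AGS}; we include the short proof. We write $\abs{z-z'}$ for the Hamming distance.

\begin{lemma}\label{L:cover}
Let $G$ be a finite connected labelled graph and $\ell\ge2$. There are a finite connected cover $G'$ of girth greater than $\ell$, a finite set $I$ and a mapping $w:G'\to\{0,1\}^I$ such that $\abs{w(x)-w(y)}$ is at most the graph distance of $x$ and $y$, with equality whenever $\abs{w(x)-w(y)}\le\ell$.
\end{lemma}

\begin{proof}
Passing to a component of the product with the Cayley graph of a suitable finite quotient of $\Gamma$, we may assume that $G$ has girth greater than $\ell$. Let $I$ be its set of edges. Lift each edge $e$ from $x$ to $y$ to edges from $(x,z)$ to $(y,z+1_e)$, where $z\in(\mathbb Z/2)^I$. Let $G'$ be a component of this cover and $w(x,z)=z$. The inequality is clear.

If $(x,z),(y,z')\in G'$, then $z+z'$ is a set of edges whose vertices of odd degree are $x$ and $y$ (none if $x=y$). If it has at most $\ell$ elements, it contains no cycle, so it is a simple path from $x$ to $y$. This path lifts to a path from $(x,z)$ to $(y,z')$.
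\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:graphs}]
{\tt Step 1.} The set $M_t$.

Let $\ell=3t^4$. Lemma~\ref{L:cover}, applied to the full graph with one vertex, gives a finite full graph $K$ and a mapping $w_K$. Put
$$\varrho(k,k')=\abs{w_K(k)-w_K(k')}^{1/2}=\norm{w_K(k)-w_K(k')}_2.$$
Apply the lemma also to a component of $G_n\times K$. We get a cover $G_n'$ of $G_n$, a mapping $w_n$ and a label-preserving graph morphism $\pi:G_n'\to K$.

Take unit vectors $\eta_0,\eta_1\in\er^2$ with $\ip{\eta_0}{\eta_1}=\exp(-t^{-2})$. For $x\in G_n'$ put $v(x)=\bigotimes_i\eta_{w_n(x)_i}$, using mutually orthogonal spaces for different $n$. Then $\ip{v(x)}{v(y)}=\exp(-\abs{w_n(x)-w_n(y)}/t^2)$ for $x,y\in G'_n$. Let $M_t$ be the disjoint union of the graphs $G_n'$, embedded into $\ell^2$ by $x\mapsto(w_K(\pi x),t\,v(x))$. So
$$d(x,y)^2=\varrho(\pi x,\pi y)^2+2t^2\big(1-\ip{v(x)}{v(y)}\big).$$
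The set is bounded. Since $s/2\le1-\mathrm e^{-s}\le s$ on $[0,1]$, we have:
\begin{itemize}
\item[(i)] $M_t$ is $1$-separated, and $d(x,y)\le2$ for adjacent vertices;
\item[(ii)] $d(x,y)\le2t$ if $\pi x=\pi y$;
\item[(iii)] $d(x,y)\ge t$ unless $x$ and $y$ are joined by a path of length less than $t^2$.
\end{itemize}

{\tt Step 2.} An extension operator.

Choose a finite set $N\subset M_t$ containing the base point, with $\pi(N)=\pi(M_t)$. Suppose that $\F(M_t)$ has the $C'$-BAP, and let $C>C'\ge1$. We will show that $C\ge t/11$. By the usual small perturbation, there is a finite-rank operator $T$ with $\norm T\le C$ which fixes $\delta(N)$ and has range in $\lin\delta(M_t)$. For some $n$, the set $W=G_1'\cup\dots\cup G_{n-1}'$ contains $N$, and $\F(W)$ contains the range of $T$.

For a mapping $\Phi$ from $W$ into a Banach space put $\Ex\Phi(x)=\Phi(0)+\widehat\Phi(T\delta(x))$, $x\in M_t$, where $\widehat\Phi$ is the linearization of $\Phi-\Phi(0)$. Then $\Ex$ is linear and commutes with bounded linear operators on the target. Moreover, $\Ex\Phi=\Phi$ on $N$ and $L(\Ex\Phi)\le CL(\Phi)$.

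{\tt Step 3.} Test mappings.

Attach trees to $W$ to get a full graph $Y$. The group $\Gamma$ acts isometrically on $\ell^1(Y)$ by $e_y\cdot\gamma=e_{y\gamma}$. Let $k\in K$. If $y\in W$ and the graph distance from $\pi y$ to $k$ is at most $t^4$, put $\sigma_k(y)=y\gamma\in Y$, where $\gamma$ is the word of the shortest path from $\pi y$ to $k$. Closed paths in $K$ of length at most $3t^4$ carry words trivial in $\Gamma$. Consequently, whenever both sides are defined,
\begin{equation}\label{eq:sigma}
\begin{aligned}
\sigma_k(y)&=\sigma_k(y')&&\text{if $y,y'$ are joined by a path of length less than $t^2$,}\\
\sigma_{ks}(y)&=\sigma_k(y)s&&\text{for }s\in S.
\end{aligned}
\end{equation}
For $y\in W$ put
$$\chi_k(y)=\big(1-t^{-2}\varrho(\pi y,k)\big)^+,\qquad\Phi_k(y)=\chi_k(y)\,e_{\sigma_k(y)}\in\ell^1(Y),$$
with $\Phi_k(y)=0$ if $\chi_k(y)=0$. If $\chi_k(y)>0$, the graph distance from $\pi y$ to $k$ is less than $t^4$. So $\sigma_{k'}(y)$ is then defined for $k'=k$ and for all neighbours $k'$ of $k$.

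We have $L(\chi_k)\le t^{-2}$. By \eqref{eq:sigma} and (iii), points with different values of $\sigma_k$ are at distance at least $t$. Hence $L(\Phi_k)\le2/t$. By \eqref{eq:sigma} again, the mapping $\Delta=\Phi_k\cdot s-\Phi_{ks}$ satisfies $\norm{\Delta(y)}=\abs{\chi_k(y)-\chi_{ks}(y)}\le t^{-2}$. By (i), $L(\Delta)\le2t^{-2}$.

Put $h(x)=\Ex\Phi_{\pi x}(x)$ for $x\in G_n'$. Fix $x$, let $k=\pi x$, and take $x_0\in N$ with $\pi x_0=k$. By (ii), $d(x,x_0)\le2t$. The sum of the coordinates of $h(x)$ is $\Ex\chi_k(x)$, and $\Ex\chi_k(x_0)=1$. Thus
\begin{equation}\label{eq:mass}
\norm{h(x)}\ge1-2C/t.
\end{equation}
If an edge labelled $s$ goes from $x$ to $x'$, then $\pi x'=ks$ and
\begin{equation}\label{eq:invariant}
\begin{aligned}
\norm{h(x)\cdot s-h(x')}&\le\norm{\Ex\Delta(x)}+\norm{\Ex\Phi_{ks}(x)-\Ex\Phi_{ks}(x')}\\
&\le\frac1{t^2}+C\cdot\frac2{t^2}\cdot2t+C\cdot\frac2t\cdot2\le\frac{9C}t.
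\end{aligned}
\end{equation}

{\tt Step 4.} The forest.

The graph $G_n'\times Y$ covers $G_n'$, so it is $4$-regular. It has no cycle. Indeed, a cycle would carry a nonempty cyclically reduced word, which is then carried by closed paths in both $G_n'$ and $Y$. The path in $Y$ cannot enter the attached trees, so it lies in some $G_m'$ with $m<n$. All powers of the word would be carried by both $G_m$ and $G_n$, contrary to Lemma~\ref{L:words}.

In a $4$-regular forest, at least $2j$ edges leave any set of $j$ vertices. Apply this to the level sets of the finitely supported function $H(x,y)=\abs{h(x)(y)}$. We get
$$2\sum_zH(z)\le\sum_{\text{edges }zz'}\abs{H(z)-H(z')}.$$
The graph $G_n'$ has twice as many edges as vertices. So \eqref{eq:mass} and \eqref{eq:invariant} yield $1-2C/t\le9C/t$, that is, $C\ge t/11$.
\end{proof}

\section{Proofs of the main results and final remarks}\label{s:final}

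\begin{proof}[Proof of Theorem~\ref{T:main}]
The projection exists by Propositions~\ref{P:finite} and~\ref{P:sufficient}.

For optimality take an $n$-dimensional $F\subset\ell^\infty$ with $\lambda(F,\ell^\infty)=\lambda_n$. By \eqref{eq:local} there are finite-dimensional subspaces $F\subset E_1\subset E_2\subset\dots$ with $\lambda(F,E_j)\to\lambda_n$. Let $N_i$ be a finite $i^{-2}$-dense subset of $B_F+i^{-1}B_{E_i}$ and put
$$M=B_F\cup\bigcup_iN_i.$$
This set is compact. It has Hausdorff dimension $n$, since $M\setminus B_F$ is countable. Proposition~\ref{P:lower} applies to each $E_j$ with $t_i=1/i$. So $C\ge\lambda_n$ whenever $\F(M)$ is $C$-complemented.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:crit}]
Assertion (a) follows from Propositions~\ref{P:sufficient} and~\ref{P:necessary}.

For (b) we may assume that $M$ is complete. Let $\Pi$ be given by Proposition~\ref{P:necessary}. Each $b\in\Der(N)$ defines $\bar b\in\Der(M)$ by $\bar b(f)=b(f|_N)$, and $\bar b$ is a current if $b$ is. The measure $\abs{\Pi\bar b}\le C\abs b$ is carried by $N$. By locality, $\Pi\bar b(f)$ depends only on $f|_N$. Bounded Lipschitz functions extend from $N$ to $M$ with the same Lipschitz constant and supremum norm, so $\Pi\bar b$ defines a current on $N$. This gives a projection of $\Der(N)$ onto $\Cur(N)$ of norm at most $C$, and (a) applies.
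\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:convex}]
If $\Lambda(X)<\infty$, then $X$ is isomorphic to a Hilbert space. So (a) follows from Propositions~\ref{P:hilbert} and~\ref{P:sufficient}.

In (b) we may assume that $M$ is closed, hence weakly closed, and that $0\in M$. Then (a) gives one implication. Conversely, let $\F(M)$ be $C$-complemented. If $E$ is spanned by finitely many points of $M$, then $M\cap E$ has an interior point in $E$. After translating this point to the origin, Proposition~\ref{P:lower} gives $\lambda(F,E)\le C$ for all $F\subset E$. By \eqref{eq:local}, $\lambda(F,X)\le C$ for every finite-dimensional $F\subset\lin M$. Since $\lin M$ is dense, a small perturbation of a basis gives the same for every finite-dimensional $F\subset X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:example}]
Translate the sets $M_t$ so that the distance from each $M_t$ to the union of the others is at least $\diam M_t$, and let $M$ be their union. It is $1$-separated. Sending $M\setminus M_t$ to a point of $M_t$ defines a $1$-Lipschitz retraction. So each $\F(M_t)$ is the range of a norm-one projection on $\F(M)$. By Proposition~\ref{P:graphs}, $\F(M)$ fails the bounded approximation property.

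Suppose that $\F(M)$ is $C$-complemented. Then so is $Z=\F(M_t)$ for every $t$. As $M_t$ is bounded and uniformly discrete, $Z$ is isomorphic to $\ell^1$. So it has the approximation property and the Radon--Nikod\'ym property.

By Grothendieck's argument (see \cite[Theorem VIII.4.1]{DU} for $C=1$) the space $Z$ then has the $C$-BAP. Indeed, let $u\in Z^*\widehat\otimes_\pi Z$. By the approximation property, its projective norm equals its nuclear norm as an operator on $Z$. By the Radon--Nikod\'ym property this equals its Pietsch integral norm. Composing with the projection from $Z^{**}$ shows that the latter is at most $C$ times the integral norm. Thus
$$\abs{\operatorname{tr}u}\le C\sup\{\abs{\operatorname{tr}Tu};\ T\text{ of finite rank},\ \norm T\le1\},$$
and the $C$-BAP follows from the separation theorem. For $t>11C$ this contradicts Proposition~\ref{P:graphs}.
\end{proof}

\begin{remark}
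The assumption $\Ha^{n+1}(M)=0$ entered only through Lemma~\ref{L:rank}. So the bound of Theorem~\ref{T:main} holds for every proper space all of whose Lipschitz images in $\er^{n+1}$ are Lebesgue null.

Hausdorff dimension cannot be replaced by topological dimension. By \cite{HLP} there is a metric space homeomorphic to the Cantor set whose free space contains a complemented copy of $c_0$. This free space is not complemented in its bidual, because $c_0$ is not.
\end{remark}

\end{document}
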